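\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Hom}{Hom}
\allowdisplaybreaks[1]

\begin{document}
\title[The order of the harmonic volume]
{A spectral lower bound for the order\\ of the harmonic volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every compact Riemann surface $X$ of genus $g\geq 3$,
the Abel-Jacobi image of the cycle $X-X^-$ has order at least
$c\,\lambda_1g/(\log g)^3$. Here $\lambda_1$ is the first eigenvalue of
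the hyperbolic Laplacian and $c>0$ is an absolute constant.
In particular, a surface for which twice the harmonic volume vanishes
satisfies the Yang-Yau inequality of a hyperelliptic curve, up to a
logarithmic factor.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a compact Riemann surface of genus $g\geq 3$. Embed it in its
Jacobian $J$, and write $X^-$ for its image under $-1$.
Harris \cite{H-1} showed that the primitive part of the Abel-Jacobi image
of $X-X^-$ is $2I$, where $I$ is his harmonic volume.
We write $N(X)\in\{1,2,\ldots,\infty\}$ for the order of $2I$.
A hyperelliptic curve has $N(X)=1$.
No other curve with $N(X)=1$ seems to be known, and the zero locus of $2I$
has not been determined; see the survey \cite{T-2} and the question of
Clemens in \cite{Hain}.

The known nonvanishing results are mainly of two kinds.
Those of the first kind concern special curves.
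Harris \cite{H-2} for the Fermat quartic, Tadokoro \cite{T-1} for the
Klein quartic, and Otsubo \cite{O} for Fermat curves of degree at most
$1000$ evaluated iterated integrals numerically.
Eskandari and Murty \cite{EM} and Kerr, Li, Qiu and Yang \cite{KLQY}
used correspondences on Fermat and modular curves to reduce to points of
infinite order in $J$.
Those of the second kind concern sufficiently general members of a family:
see Ceresa \cite{Ce}, Gao and Zhang \cite{GZ}, Kerr and Tayou \cite{KT},
and Baldi, Binyamini and Urbanik \cite{BBU}.
There are also arithmetic methods, from Bloch \cite{Bl} to Shnidman and
Sweeting \cite{SS}. They show that the cycle itself is nontrivial, but it
is not known that nontriviality of the cycle implies nontriviality of its
complex Abel-Jacobi image. On the other hand, $N(X)$ can be finite for a
nonhyperelliptic curve \cite{Be}.

We give a lower bound which holds for all Riemann surfaces.
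Let $\lambda_1(X)$ be the first positive eigenvalue of the Laplacian of
the hyperbolic metric.

\begin{mainthm}[Theorem \ref{main}]
There is an absolute constant $c>0$ such that every compact Riemann
surface $X$ of genus $g\geq 3$ satisfies
$$N(X)\geq c\,\frac{\lambda_1(X)\,g}{(\log g)^3}.$$
\end{mainthm}

The model is the inequality of Yang and Yau \cite{YY}: if $X$ has a
meromorphic function of degree $d\geq1$, then
\begin{equation}\label{YY}
d\geq \lambda_1(X)(g-1)/2 .
\end{equation}
Thus the order of the harmonic volume constrains $\lambda_1$ as the
gonality does, up to the logarithm. For instance, $2I=0$ forces
$\lambda_1\leq C(\log g)^3/g$, while hyperellipticity forces
$\lambda_1\leq 4/(g-1)$. The theorem assumes nothing about automorphisms,
periods, the systole or a field of definition. It gives
$N(X)\geq c'g/(\log g)^3$ for all modular and Shimura curves of congruence
level, and for random covers of a fixed surface
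(Corollary \ref{examples}).

The theorem falls short of a complete answer. It does not prove that
$2I=0$ implies hyperellipticity, nor that $N(X)$ is infinite, and for the
curves of \cite{EM} and \cite{KLQY} it is weaker than what is proved
there. It bears on algebraic equivalence only under the Hodge-theoretic
hypothesis of Proposition \ref{cycles}.

The earlier computations need explicit $1$-forms, and \cite{T-1} is
arranged so that the correction term in the definition of $I$ vanishes.
We compute no value of $I$, and the correction term plays the main role.
We find about $g/\log g$ disjoint short handles in $X$
(Lemma \ref{handles}). Each gives a primitive, away from the handle, of
one fixed $2$-form $\mu$ of total mass one. If $MI=0$, then $M$ times the
difference of two such primitives is the differential of an
$\R/\Z$-valued function (Lemma \ref{periods}). When $\lambda_1$ is large,
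this function is almost constant away from the two handles
(Proposition \ref{phase}). The primitives can then be patched together,
which contradicts $\int_X\mu=1$. The first step rests on the familiar
description of the harmonic volume by holonomy of circle bundles; see
de Jong \cite{dJ}. An estimate for the Green function is proved in the
Appendix.

\section{The harmonic volume}
We follow \cite{H-1} and \cite{P}. Let $H$ be the group of real harmonic
$1$-forms on $X$ with integral periods. It is identified with $H_1(X;\Z)$,
and carries the pairing $(a,b)=\int_Xa\wedge b$.
Let $(H^{\otimes3})'$ be the kernel of the map
$$H^{\otimes 3}\to H^{\oplus3},\qquad
a\otimes b\otimes c\mapsto\bigl((a,b)c,\ (b,c)a,\ (c,a)b\bigr).$$
If $\kappa=\sum_ka_k\otimes b_k$ satisfies $\sum_k(a_k,b_k)=0$, there is a
function $\psi$, unique up to a constant, with
$d{*}d\psi=\sum_ka_k\wedge b_k$.

\begin{defn}
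For a loop $\gamma$ with base point $x_0$ and homology class $c$, put
$$I_{x_0}(\kappa\otimes c)=\sum_k\int_\gamma a_kb_k-\int_\gamma{*}d\psi
\quad\mathrm{mod}\ \Z,$$
where $\int_\gamma a_kb_k$ is Chen's iterated integral. The restriction of
$I_{x_0}$ to $(H^{\otimes3})'$ does not depend on $x_0$. It is the
\emph{harmonic volume} $I$.
\end{defn}

By a \emph{handle} we mean a union $T=\alpha\cup\beta$ of two simple
closed curves which meet in a single point or arc and have intersection
number $\pm1$. A regular neighborhood of $T$ is a torus with one hole.
Hence the complement of finitely many disjoint handles is connected.

Fix a smooth $2$-form $\mu$ with $\int_X\mu=1$, and let
$T_j=\alpha_j\cup\beta_j$ be disjoint handles. Let $a_j,b_j\in H$ be dual
to $\alpha_j,\beta_j$, oriented so that $(a_j,b_j)=1$. On
$X\setminus T_j$ we can write $a_j=d\tilde u_j$. We define $\psi_j$ and a
$1$-form $\zeta_j$ on $X\setminus T_j$ by
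\begin{equation}\label{zeta}
d{*}d\psi_j=a_j\wedge b_j-\mu,\qquad \int_X\psi_j\,\mu=0,\qquad
\zeta_j=\tilde u_jb_j-{*}d\psi_j .
\end{equation}
Then $d\zeta_j=\mu$.

\begin{lem}\label{periods}
Suppose that $MI=0$ for a positive integer $M$. Fix a point $x_0$ outside
all the handles. Then
$$z_{ij}(x)=\exp\Bigl(2\pi\sqrt{-1}\,M\int_{x_0}^x(\zeta_i-\zeta_j)\Bigr)$$
is single-valued on $X\setminus(T_i\cup T_j)$, and
$z_{ij}z_{jk}=z_{ik}$ on $X\setminus(T_i\cup T_j\cup T_k)$.
\end{lem}
\begin{proof}
Let $\gamma$ be a loop in $X\setminus(T_i\cup T_j)$, with class $c$, and
put $\kappa=a_i\otimes b_i-a_j\otimes b_j$. The class $c$ is orthogonal to
$a_i,b_i,a_j,b_j$, so $\kappa\otimes c\in(H^{\otimes3})'$.
Since $\int_\gamma b_i=0$, we have
$\int_\gamma a_ib_i=\int_\gamma\tilde u_ib_i$, and likewise for $j$. Hence
$$\int_\gamma(\zeta_i-\zeta_j)=I(\kappa\otimes c)\quad\mathrm{mod}\ \Z .$$
This proves the first claim. The second holds because the complement of
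three handles is connected.
\end{proof}

\section{The cycle $X-X^-$ and the order of the harmonic volume}
Integration over a $3$-chain bounding $X-X^-$ defines
$$\nu\in\Hom(H^3_{\rm prim}(J;\Z),\R/\Z),$$
the primitive part of the Abel-Jacobi image. The exterior product gives a
homomorphism $w\colon(H^{\otimes3})'\to H^3_{\rm prim}(J;\Z)$.

\begin{thm}[Harris \cite{H-1}; see also \cite{P}]\label{harris}
We have $\nu\circ w=2I$.
\end{thm}

\begin{prop}\label{cycles}
The number $N(X)$ divides $m\geq1$ in each of the following cases.
\begin{enumerate}
\item The Abel-Jacobi image of $m(X-X^-)$ is zero.
\item The cycle $m(X-X^-)$ is algebraically equivalent to zero, and
$H^3_{\rm prim}(J;\Q)$ has no nonzero sub-Hodge structure of type
$\{(2,1),(1,2)\}$.
\end{enumerate}
\end{prop}
\begin{proof}
Case (1) follows from Theorem \ref{harris}. The Abel-Jacobi images of the
algebraically trivial cycles form a subtorus attached to a sub-Hodge
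structure of level at most one. In case (2) this subtorus has zero image
in the primitive quotient, so $m\nu=0$.
\end{proof}

The hypothesis on $H^3_{\rm prim}$ in (2) holds, for example, if the Hodge
group of $J$ is $\mathrm{Sp}_{2g}$.

\section{The harmonic volume for a surface with a spectral gap}
Put $\lambda=\lambda_1(X)$ and $\ell=\log g$. We write $A\lesssim B$ if
$A\leq CB$ for an absolute constant $C$. By \eqref{YY} with $d\leq g+1$,
we have $\lambda\leq4$. Until Theorem \ref{main}, we assume that $g$ is
large and that $\lambda\geq1/g$.

\subsection{Many disjoint short handles}
Consider the closed geodesics of length less than $10^{-2}$. Their
standard collars are disjoint \cite[Chapter 4]{Bu}, and each is conformal
to a flat cylinder of circumference one. Removing a piece of height $20$
from both ends of a collar leaves a cylinder
$$Y=[0,m]\times\R/\Z$$
with coordinates $(s,t)$. The height $m$ depends on $Y$ and can be
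arbitrarily large. Let $X_0$ be the closure of the complement of these
cylinders.

We change the hyperbolic metric conformally inside the collars so that it
is $ds^2+dt^2$ for $-10\leq s\leq m+10$. This can be done so that the new
metric has uniformly bounded geometry, and is uniformly comparable with
the hyperbolic metric on the $10$-neighborhood of $X_0$.
From now on distances, norms, the area form $dA$ and the Laplacian, given
by $\Delta f\,dA=d{*}df$, refer to the new metric. Local elliptic
estimates \cite{GT} hold with absolute constants. The area of $X_0$ is
comparable with $g$.

Triangulate $X_0$ by $O(g)$ triangles, each uniformly bi-Lipschitz to a
standard one, with bounded valence and with the points $(0,0)$ and $(m,0)$
of every cylinder among the vertices. By a \emph{face} we mean a closed
triangle or one of the cylinders $Y$. For a face $F$, let $F^r$ be the
$r$-neighborhood of $F\cap X_0$.
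Let $\Gamma$ be the graph formed by the edges of the triangulation and the
\emph{long edges} $[0,m]\times\{0\}$. It has $O(g)$ edges, and
$H_1(\Gamma)\to H_1(X)$ is onto.

\begin{lem}\label{handles}
There are $n\gtrsim g/\ell$ handles $T_1,\ldots,T_n\subset\Gamma$, at
mutual distance at least $10$, each having $O(\ell)$ edges.
\end{lem}
\begin{proof}
Suppose that $k$ handles have been chosen, with $k\leq c_1g/\ell$.
Delete the edges at distance less than $10$ from them. If $c_1$ is small,
at most $g/4$ edges are deleted.

Next we use the ball-growing argument of Awerbuch \cite{Aw}. Let $E$ be
the number of edges of $\Gamma$, and put $\delta=g/(4E)\gtrsim1$. Choose a
vertex. Take the smallest combinatorial ball around it for which the
number of edges leaving the ball is at most $\delta$ times the number of
edges inside. Its radius is $O(\ell)$, since until then the number of
edges inside grows by a factor $1+\delta$ at each step. Delete the edges
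leaving this ball, and repeat in the rest of the graph. This deletes at
most $g/4$ further edges, and leaves components of combinatorial radius
$O(\ell)$.

Deleting one edge lowers the rank of the intersection form on the cycle
space by at most two. So the rank is still at least $g$, and the form is
nonzero on some component. Take a shortest-path spanning tree of that
component. Two of its fundamental cycles have nonzero intersection number.
They have $O(\ell)$ edges and meet in a connected subset of the tree, so
they form a handle.
\end{proof}

Let $S_j$ be the closed $3$-neighborhood of $T_j$. The $S_j$ are disjoint,
each meets $O(\ell)$ faces, and each face meets $O(1)$ of them.
We say that $T_j$ \emph{uses} $Y$ if it contains the long edge of $Y$.
At most one handle uses a given cylinder.

\subsection{Poincar\'e duals of the handles}
Fix a smooth form $\mu\geq0$ supported in $X_0$, with $\int_X\mu=1$ and
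$\mu\lesssim g^{-1}dA$.

Let $\delta_{\alpha_j}$ be the current of integration along $\alpha_j$.
We regularize it as $\hat a_j=\delta_{\alpha_j}-d\chi_j$, in such a way
that
\begin{itemize}
\item $\chi_j$ is supported in the $2$-neighborhood of $\alpha_j$;
\item $\hat a_j$ is smooth, with $C^1$-norm $O(1)$;
\item on each cylinder $\hat a_j=q_j\,dt$, where $q_j=\pm1$ if $\alpha_j$
contains the long edge and $q_j=0$ otherwise.
\end{itemize}
For this, cover $X$ by small neighborhoods of the cylinders and small
discs disjoint from the cylinders. Take bounded local primitives of
$\delta_{\alpha_j}-q_jdt$ on the former and of $\delta_{\alpha_j}$ on the
latter, and glue them by a partition of unity.
Define $\hat b_j$ and $q_j'$ from $\beta_j$ in the same way. Then
$$a_j=\hat a_j+du_j,\qquad b_j=\hat b_j+dv_j,\qquad
\int_Xu_j\,\mu=\int_Xv_j\,\mu=0,$$
for smooth functions $u_j,v_j$. The functions $\Delta u_j$ and
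$\Delta v_j$ are $O(1)$ and supported in $S_j\cap X_0$.
In \eqref{zeta} we take $\tilde u_j=u_j-\chi_j$. Outside the
$2$-neighborhood of $T_j$, the functions $u_j,v_j$ are harmonic and
\begin{equation}\label{zeta2}
\zeta_j=u_j\,dv_j-{*}d\psi_j .
\end{equation}

\begin{lem}\label{bessel}
For real numbers $t_j$ we have
$\|\sum_jt_jdu_j\|_{L^2}^2\lesssim\ell\sum_jt_j^2$.
The oscillation of each $u_j$ on $X$ is $O(\ell)$.
The same statements hold for $v_j$.
\end{lem}
\begin{proof}
For a smooth function $f$, the form $df$ is orthogonal to $a_j$. It is
also orthogonal to $dt$ on each cylinder, by periodicity in $t$. Hence
\begin{equation}\label{orth}
\int_X\langle du_j,df\rangle\,dA=-\int_{X_0}\langle\hat a_j,df\rangle\,dA.
\end{equation}
The $\hat a_j$ have disjoint supports, and
$\int_{X_0}|\hat a_j|^2dA\lesssim\ell$. Taking $f=\sum_jt_ju_j$ gives the
first claim.

Let $R\subset\R$ be the image under $u_j$ of the $O(\ell)$ triangles which
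meet $S_j$. On a triangle $F$, the oscillation of $u_j$ is
$\lesssim1+\|du_j\|_{L^2(F^1)}$. By the first claim and the
Cauchy-Schwarz inequality, $R$ has measure $O(\ell)$.
In \eqref{orth} take $f=\varphi(u_j)$, where $\varphi'\geq0$ is supported
outside $R$. We get $\int_X\varphi'(u_j)|du_j|^2dA=0$. So the interval
$u_j(X)$ contains no regular value outside $R$, and the second claim
follows from Sard's theorem.
\end{proof}

We now collect all the local errors of $T_j$ in one function $e_j\geq0$.
For a face $F$, put
$$D_j(F)=\sup_{F^3}\,\bigl(|du_j|+|dv_j|+1_{S_j}\bigr).$$
On a triangle $F$, put $e_j=D_j(F)^2$.
On a cylinder $Y$, let $p_j,p_j'$ be the means of
$\partial_su_j,\partial_sv_j$, and let $d(s)=\min(s,m-s)$. There we put
$$e_j=D_j(Y)^2e^{-d(s)}+p_j^2+p_j'^2+|p_jq_j'|+|p_j'q_j| .$$
Write $a_j\wedge b_j=r_j\,dA$. Choose a smooth function
$0\leq\tau_j\leq1$, with $C^2$-norm $O(1)$, which is $0$ on the
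$2$-neighborhood of $T_j$ and $1$ outside $S_j$.

\begin{lem}\label{density}
Almost everywhere on $X$ we have
\begin{equation}\label{dom}
|r_j|+|du_j|^2+|dv_j|^2+|\Delta u_j|+|d\tau_j|^2+|\Delta\tau_j|
\lesssim e_j .
\end{equation}
For every face $F$ we have
\begin{equation}\label{sum}
\sum_j\int_Fe_j\,dA\lesssim\ell .
\end{equation}
\end{lem}
\begin{proof}
On a triangle \eqref{dom} is clear. On a cylinder $u_j$ is harmonic, so
its Fourier expansion gives
$$du_j=p_j\,ds+O\bigl(D_j(Y)e^{-d(s)}\bigr),\qquad |p_j|\lesssim D_j(Y),$$
and similarly for $v_j$. Also $|q_j|,|q_j'|\leq D_j(Y)$. This bounds the
first three terms of \eqref{dom}, and the fourth is zero. If $T_j$ uses
$Y$, then $\tau_j=0$ on $Y$. Otherwise the derivatives of $\tau_j$ vanish
for $d(s)>3$, and vanish on all of $Y$ unless $D_j(Y)\geq1$.
This proves \eqref{dom}.

Suppose that $\sum_jt_j^2=1$. The function $\sum_jt_ju_j$ has Laplacian
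$O(1)$. By Lemma \ref{bessel} and the gradient estimate, its gradient is
$O(\sqrt\ell)$ everywhere. Hence $\sum_j|du_j(x)|^2\lesssim\ell$ for every
$x$, and the same holds for $v_j$. The gradient estimate also gives
$$D_j(F)^2\lesssim\int_{F^4}(|du_j|^2+|dv_j|^2)\,dA+\sup_{F^4}1_{S_j}.$$
So $\sum_jD_j(F)^2\lesssim\ell$, which is \eqref{sum} for a triangle.

On a cylinder we have
$m(\sum_jt_jp_j)^2\leq\|\sum_jt_jdu_j\|^2_{L^2}\lesssim\ell$. Hence
$m\sum_jp_j^2\lesssim\ell$, and likewise for $p_j'$. Finally, $q_j$ or
$q_j'$ is nonzero for at most one $j$. For that $j$, the numbers $m|p_j|$
and $m|p_j'|$ are at most the oscillations of $u_j$ and $v_j$, which are
$O(\ell)$.
\end{proof}

Summing \eqref{sum} over the faces gives
$\sum_j\int_Xe_j\,dA\lesssim g\ell$. After discarding half of the handles
and renumbering, we may therefore assume that
\begin{equation}\label{mass}
n\gtrsim g/\ell,\qquad \int_Xe_j\,dA\lesssim\ell^2\quad(1\leq j\leq n).
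\end{equation}

\subsection{Potentials of the handles}
Let $G(x,y)$ be the Green function of $\mu$. It is symmetric, and is
determined by
$$-d{*}dG(x,\cdot)=\delta_x-\mu,\qquad\int_XG(x,\cdot)\,\mu=0 .$$
Let $X_1$ be the $1$-neighborhood of $X_0$. The following lemma, proved in
the Appendix, is the only place where we use the meaning of $\lambda$.

\begin{lem}\label{green}
There is a constant $\gamma$, with $0<\gamma\lesssim\ell/(\lambda g)$,
such that $K=G+\gamma$ satisfies
$$K(x,y)\geq\frac1g,\qquad
\int_{X_1}K(x,y)\,dA(y)\lesssim\frac{\ell}{\lambda}
\qquad(x,y\in X).$$
\end{lem}

For every smooth function $f$ we have
\begin{equation}\label{rep}
f(x)-\int_Xf\mu=-\int_XK(x,y)\,\Delta f(y)\,dA(y).
\end{equation}
Define
$$U_j(x)=\int_XK(x,y)e_j(y)\,dA(y)\geq0 .$$
By \eqref{zeta}, \eqref{dom}, \eqref{mass} and \eqref{rep},
\begin{equation}\label{pot}
|u_j|\lesssim U_j,\qquad|\psi_j|\lesssim U_j+\gamma,\qquad
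\int_XU_j\,\mu=\gamma\int_Xe_j\,dA\lesssim\frac{\ell^3}{\lambda g}.
\end{equation}

\begin{lem}\label{average}
For every face $F$,
$$\frac1n\sum_{j=1}^n\,\sup_{F\cap X_0}U_j\lesssim\frac{\ell^3}{\lambda g}.$$
\end{lem}
\begin{proof}
For a face $E$, put $k_E(x)=\int_{E^1}K(x,y)\,dA(y)$. We first show that
\begin{equation}\label{face}
\int_EK(x,y)e_j(y)\,dA(y)\lesssim k_E(x)\int_Ee_j\,dA\qquad(x\in X_0).
\end{equation}
If $E$ is a triangle, this holds because $e_j$ is constant on $E$.
If $E$ is a cylinder, $e_j$ depends only on $s$. Let $k(s)$ be the mean of
$K(x,\cdot)$ on the circle of height $s$. It is affine on $[0,m]$, so it
is at most $\max(k(0),k(m))$ there. On $[-1,1]$ we have $k\geq1/g$ and
$k''\leq C/g$. Thus $k+C(1-s^2)/(2g)$ is concave and positive, and
$k(0)\lesssim\int_{-1}^1k\,ds\leq k_E(x)$. The other end is the same,
and \eqref{face} follows.

Next, $k_E\geq0$ and $\Delta k_E\geq-1_{E^1}$. The mean value inequality
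gives
$$\sup_{F\cap X_0}k_E\lesssim\int_{F^1}k_E\,dA+\sup_{F^1}1_{E^1}.$$
The sets $E^1\subset X_1$ have bounded overlap. By Lemma \ref{green},
$\sum_E\sup_{F\cap X_0}k_E\lesssim\ell/\lambda$.
Together with \eqref{face} and \eqref{sum}, this gives
$\sum_j\sup_{F\cap X_0}U_j\lesssim\ell^2/\lambda$.
Now divide by $n\gtrsim g/\ell$.
\end{proof}

\subsection{Values of the harmonic volume on pairs of handles}
Suppose that $MI=0$, and put
$$\vartheta=\frac{M\ell^3}{\lambda g}.$$
For a large absolute constant $C_1$, define
$$O_j=\{x\in X_0\setminus S_j\,;\ MU_j(x)\leq C_1\vartheta\}.$$
By Markov's inequality, \eqref{pot} and Lemma \ref{average}, we can fix
$C_1$ so that the following hold for large $g$.
\begin{enumerate}
\item[(A)] We have $\mu(O_j)\geq4/5$ for every $j$.
\item[(B)] For every face $F$ there is an index $j(F)$ with
$F\cap S_{j(F)}=\emptyset$ and $F\cap X_0\subset O_{j(F)}$.
\end{enumerate}
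Here we used that $\mu(S_j)\lesssim\ell/g$, and that a face meets only
$O(1)$ of the $S_j$.

\begin{prop}\label{phase}
For each pair $i,j$ there is a complex number $m_{ij}$ such that
$|z_{ij}-m_{ij}|\lesssim\vartheta$ on $O_i\cap O_j$.
\end{prop}
\begin{proof}
Assume that $i\neq j$. Put $\psi=\psi_i-\psi_j$ and $\tau=\tau_i\tau_j$,
and let
$$h=\sech(\sqrt M\,u_i)\,\sech(\sqrt M\,u_j)\,\sech(M\psi),\qquad
Z=\tau\,h\,z_{ij}.$$
Since $\tau$ vanishes near both handles, $Z$ is a smooth function on $X$.
We claim that
\begin{equation}\label{lapZ}
|\Delta Z|\leq C_2\bigl(M(e_i+e_j)+M^2\sech(M\psi)\,|d\psi|^2\bigr)
\end{equation}
almost everywhere, for an absolute constant $C_2$.

It suffices to check this outside the $2$-neighborhoods of $T_i$ and
$T_j$. There we write $hz_{ij}=e^W$ locally. By \eqref{zeta2},
$$d\,\mathrm{Im}\,W=2\pi M(u_i\,dv_i-u_j\,dv_j-{*}d\psi).$$
The form ${*}d\psi$ is divergence free, the functions $u_i,v_i,u_j,v_j$
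are harmonic, and $\Delta\psi=r_i-r_j$. So \eqref{dom} gives
\begin{align*}
|dW|^2&\lesssim M(1+Mu_i^2+Mu_j^2)(e_i+e_j)+M^2|d\psi|^2,\\
|\Delta W|&\lesssim M(e_i+e_j)+M^2|d\psi|^2 .
\end{align*}
The function $x^2\sech x$ is bounded, so $h(1+Mu_i^2+Mu_j^2)\lesssim1$.
Also $h\leq\sech(M\psi)$. Since
$$|\Delta Z|\lesssim h\bigl(|\Delta\tau|+|d\tau|^2+|dW|^2+|\Delta W|\bigr),$$
we obtain \eqref{lapZ}.

The last term of \eqref{lapZ} is a Laplacian, up to an error of the same
kind as the first term. Let $\Phi$ be the even function with
$\Phi''=\sech$ and $\Phi(0)=0$. Then $|\Phi'|\leq\pi/2$ and
$0\leq\Phi(x)\leq\pi|x|/2$, and
$$\Delta\Phi(M\psi)=M^2\sech(M\psi)|d\psi|^2+M\Phi'(M\psi)(r_i-r_j).$$
Hence, for a complex number $\omega$ with $|\omega|=1$, the function
$$f=\mathrm{Re}(\omega Z)+C_2\Phi(M\psi)$$
satisfies $-\Delta f\lesssim M(e_i+e_j)$. Put $m_{ij}=\int_XZ\mu$.
We apply \eqref{rep} to $f$, and use $K\geq0$ and $\Phi\geq0$. With
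\eqref{pot}, this gives
$$\mathrm{Re}\bigl(\omega(Z-m_{ij})\bigr)\lesssim
M(U_i+U_j)+M\int_X|\psi|\,\mu\lesssim M(U_i+U_j)+\vartheta .$$
As $\omega$ is arbitrary, $|Z-m_{ij}|\lesssim\vartheta$ on $O_i\cap O_j$.
On this set $\tau=1$, and \eqref{pot} shows that $\sqrt M|u_i|$,
$\sqrt M|u_j|$ and $M|\psi|$ are $O(\vartheta)$.
So $|Z-z_{ij}|=1-h\lesssim\vartheta$ there, and the result follows.
\end{proof}

\begin{thm}\label{main}
There is an absolute constant $c>0$ such that
$$N(X)\geq c\,\frac{\lambda_1(X)\,g}{(\log g)^3}$$
for every compact Riemann surface $X$ of genus $g\geq3$.
\end{thm}
\begin{proof}
We may assume that $N(X)$ is finite. Put $M=2N(X)$, so that $MI=0$.
We show that $\vartheta$ cannot be smaller than a suitable absolute
constant. Suppose that it is. Since $\lambda\leq4$ and $M\geq2$, it follows
that $g$ is large and $\lambda\geq1/g$. So all the results of this section
apply.

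By (A), any three of the sets $O_j$ have a common point. Let $c_j$ be the
value of $z_{1j}$ at some point of $O_1\cap O_j$. At a point of
$O_1\cap O_i\cap O_j$ we have $z_{ij}=\overline{z_{1i}}\,z_{1j}$ by
Lemma \ref{periods}. So Proposition \ref{phase} gives
$$|c_i\,z_{ij}\,\overline{c_j}-1|\lesssim\vartheta$$
at that point, and then on all of $O_i\cap O_j$. As $\vartheta$ is small,
we can use the principal branch of the argument to define
$$\varphi_{ij}=\frac1{2\pi M}\arg(c_i\,z_{ij}\,\overline{c_j})
\quad\text{on }O_i\cap O_j .$$
Along any arc in $O_i\cap O_j$ we have $d\varphi_{ij}=\zeta_i-\zeta_j$.
Three small angles whose sum lies in $2\pi\Z$ have sum zero. Hence
\begin{equation}\label{cocycle}
\varphi_{ij}+\varphi_{jk}=\varphi_{ik}\quad\text{on }O_i\cap O_j\cap O_k .
\end{equation}

By (B), the form $\zeta_{j(F)}$ is smooth on the face $F$, and its
differential is $\mu$. Stokes' theorem gives
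$$1=\sum_F\int_F\mu=\sum_F\int_{\partial F}\zeta_{j(F)}
=\sum_\epsilon\int_\epsilon\bigl(\zeta_{j(F_\epsilon)}-\zeta_{j(F'_\epsilon)}\bigr).$$
Here $\epsilon$ runs over the edges of the triangulation of $X_0$, each
with a chosen orientation, and $F_\epsilon,F'_\epsilon$ are the faces on
its left and right. By (B), the edge $\epsilon$ lies in
$O_{j(F_\epsilon)}\cap O_{j(F'_\epsilon)}$. So its term is the difference
of the values of $\varphi_{j(F_\epsilon)j(F'_\epsilon)}$ at its ends.

Collect these values at a vertex $x$. Let $j_1,\ldots,j_k$ be the indices
of the faces around $x$, in cyclic order. Then $x$ lies in every
$O_{j_r}$, and its total contribution is
$$\pm\bigl(\varphi_{j_1j_2}+\varphi_{j_2j_3}+\cdots+\varphi_{j_kj_1}\bigr)(x).$$
This is zero by \eqref{cocycle}. We have obtained $1=0$, a contradiction.
\end{proof}

\begin{cor}\label{examples}
\begin{enumerate}
\item There is an absolute constant $c'>0$ with the following property.
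Let $X$ be the compact Riemann surface attached to a congruence arithmetic
Fuchsian group, over any totally real field, and suppose that $g\geq3$.
Then $N(X)\geq c'g/(\log g)^3$.
\item Let $B$ be a compact Riemann surface of genus at least two, and let
$X$ be a uniformly random unramified cover of $B$ of degree $d$. There is
$c_B>0$ such that $N(X)\geq c_B\,g/(\log g)^3$ with probability tending to
one as $d\to\infty$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) The quotient of the upper half plane, with its cusps and cone points,
has spectral gap at least $3/16$. This is due to Selberg \cite{Se} and,
through the Jacquet-Langlands correspondence, to Gelbart and Jacquet
\cite{GJ}. By the Schwarz-Pick lemma, the hyperbolic area form of $X$ is
at most that of this quotient. The Dirichlet integral is conformally
invariant, so $\lambda_1(X)\geq3/16$.

(2) By Magee, Naud and Puder \cite{MNP}, with probability tending to one
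the cover is connected and $\lambda_1(X)\geq\min(\lambda_1(B),1/6)$.
\end{proof}

\begin{rem}
Hain \cite{Hain} and Pulte \cite{P} proved that the mixed Hodge structure
on the group ring of $\pi_1(X,x)$, modulo the cube of the augmentation
ideal, determines $(X,x)$, with the possible exception of two points $x$.
An exception can arise only from an isomorphism which induces $-1$ on $H$.
Such an isomorphism gives $I=-I$. By Theorem \ref{main}, there is
therefore no exception when $c\lambda_1g>(\log g)^3$.
\end{rem}

\section{Appendix}
We prove Lemma \ref{green}. Let $X_*$ be the $10$-neighborhood of $X_0$.
On $X_*$ the form $dA$ is comparable with the hyperbolic area form. So the
variational characterization of $\lambda$ gives
\begin{equation}\label{poincare}
\int_{X_*}f^2\,dA\lesssim\frac1\lambda\int_X|df|^2\,dA
\end{equation}
for every Lipschitz function $f$ which vanishes on at least half of $X_*$.
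Fix $x\in X$ and write $G=G(x,\cdot)$. Let $t_0$ be a median of $G$ on
$X_*$ with respect to $dA$.

\smallskip
\noindent\emph{The lower tail.}
For $t\geq0$, put
$$f_t=(t_0-t-G)_+,\qquad y(t)=\int_{X_*}f_t\,dA .$$
Let $m(t)=-y'(t)$ be the area of $\{f_t>0\}\cap X_*$.
Since $f_t$ vanishes near $x$,
$$\int_X|df_t|^2dA=\int_Xf_t\,\mu\lesssim\frac{y(t)}g .$$
By the Cauchy-Schwarz inequality and \eqref{poincare}, we get
$y(t)^2\lesssim m(t)y(t)/(\lambda g)$. This means that
$y\lesssim-y'/(\lambda g)$. It also gives $y(0)\lesssim1/\lambda\leq g$.
Hence $y(t_1)\leq1/g$ for some $t_1\lesssim\ell/(\lambda g)$.

The function $-G$ is subharmonic outside $X_0$, so it attains its maximum
on $X_0$. Its Laplacian is at least $-C/g$ everywhere. The mean value
inequality now gives
\begin{equation}\label{median}
t_0-\min_XG\leq t_1+O(1/g)\lesssim\frac{\ell}{\lambda g}.
\end{equation}

\smallskip
\noindent\emph{The upper tail.}
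For $t>0$, put $f=\min((G-t_0)_+,t)$. Then
$$\int_X|df|^2dA=f(x)-\int_Xf\mu\leq t .$$
By \eqref{poincare}, the set $\{G\geq t_0+t\}\cap X_*$ has area
$O(1/(\lambda t))$.

Put $G_0=G-\min_XG\geq0$. Cover $X_1$ by $O(g)$ unit balls
$B_1,B_2,\ldots\subset X_*$ with bounded overlap, ordered so that
$\inf_{B_k}G_0$ is nonincreasing. The union of the first $k$ balls has
area $\gtrsim k$. So the area bound and \eqref{median} give
$$\inf_{B_k}G_0\lesssim\frac{\ell}{\lambda g}+\frac1{\lambda k}.$$
Since $G_0\geq0$ and $\Delta G_0\leq C/g$, the weak Harnack inequality
\cite[Theorem 8.18]{GT} gives
$\int_{B_k}G_0\,dA\lesssim\inf_{B_k}G_0+1/g$. Summing over $k$, we obtain
$$\int_{X_1}G_0\,dA\lesssim\frac{\ell}{\lambda}.$$
Finally,
$$-\min_XG=\int_XG_0\,\mu\lesssim\frac1g\int_{X_1}G_0\,dA
\lesssim\frac{\ell}{\lambda g}.$$
These bounds are uniform in $x$. So we may take
$\gamma=C\ell/(\lambda g)$ for a large absolute constant $C$. Then
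$1/g\leq K(x,\cdot)\leq G_0+\gamma$, which proves the lemma.
\qed

\begin{thebibliography}{99}
\bibitem{Aw} B. Awerbuch, \emph{Complexity of network synchronization},
J. ACM \textbf{32} (1985).
\bibitem{BBU} G. Baldi, G. Binyamini and D. Urbanik, \emph{Algebraic Hodge
generic points are dense}, arXiv:2606.08882.
\bibitem{Be} A. Beauville, \emph{A non-hyperelliptic curve with torsion
Ceresa class}, C. R. Math. Acad. Sci. Paris \textbf{359} (2021).
\bibitem{Bl} S. Bloch, \emph{Algebraic cycles and values of
$L$-functions}, J. Reine Angew. Math. \textbf{350} (1984).
\bibitem{Bu} P. Buser, \emph{Geometry and spectra of compact Riemann
surfaces}, Birkh\"auser, 1992.
\bibitem{Ce} G. Ceresa, \emph{$C$ is not algebraically equivalent to $C^-$
in its Jacobian}, Ann. of Math. \textbf{117} (1983).
\bibitem{EM} P. Eskandari and V. K. Murty, \emph{On Ceresa cycles of
Fermat curves}, J. Ramanujan Math. Soc. \textbf{36} (2021).
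\bibitem{GZ} Z. Gao and S.-W. Zhang, \emph{Heights and periods of
algebraic cycles in families}, preprint, 2024.
\bibitem{GJ} S. Gelbart and H. Jacquet, \emph{A relation between
automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$},
Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978).
\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial
differential equations of second order}, 2nd ed., Springer, 1983.
\bibitem{Hain} R. Hain, \emph{The geometry of the mixed Hodge structure on
the fundamental group}, Proc. Sympos. Pure Math. \textbf{46} (1987).
\bibitem{H-1} B. Harris, \emph{Harmonic volumes}, Acta Math. \textbf{150}
(1983).
\bibitem{H-2} B. Harris, \emph{Homological versus algebraic equivalence in
a Jacobian}, Proc. Nat. Acad. Sci. U.S.A. \textbf{80} (1983).
\bibitem{dJ} R. de Jong, \emph{Torus bundles and $2$-forms on the
universal family of Riemann surfaces}, arXiv:1309.0951.
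\bibitem{KLQY} M. Kerr, W. Li, C. Qiu and T. Yang, \emph{Non-vanishing of
Ceresa and Gross-Kudla-Schoen cycles associated to modular curves},
preprint, 2024.
\bibitem{KT} M. Kerr and S. Tayou, \emph{On the torsion locus of the
Ceresa normal function}, preprint, 2024.
\bibitem{MNP} M. Magee, F. Naud and D. Puder, \emph{A random cover of a
compact hyperbolic surface has relative spectral gap
$\frac3{16}-\varepsilon$}, Geom. Funct. Anal. \textbf{32} (2022).
\bibitem{O} N. Otsubo, \emph{On the Abel-Jacobi maps of Fermat Jacobians},
Math. Z. \textbf{270} (2012).
\bibitem{P} M. Pulte, \emph{The fundamental group of a Riemann surface:
mixed Hodge structures and algebraic cycles}, Duke Math. J. \textbf{57}
(1988).
\bibitem{Se} A. Selberg, \emph{On the estimation of Fourier coefficients
of modular forms}, Proc. Sympos. Pure Math. \textbf{8} (1965).
\bibitem{SS} A. Shnidman and N. Sweeting, \emph{Nonvanishing of modified
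diagonal classes via semistable reduction}, arXiv:2612.00336.
\bibitem{T-1} Y. Tadokoro, \emph{A nontrivial algebraic cycle in the
Jacobian variety of the Klein quartic}, arXiv:math/0508433.
\bibitem{T-2} Y. Tadokoro, \emph{Harmonic volume and its applications},
arXiv:1602.02267.
\bibitem{YY} P. Yang and S.-T. Yau, \emph{Eigenvalues of the Laplacian of
compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup.
Pisa \textbf{7} (1980).
\end{thebibliography}

\end{document}
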